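\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[left=2.3cm,top=3cm,right=2.3cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\RP}{\mathbb{RP}^1}
\newcommand{\A}{\mathsf{A}}
\newcommand{\iii}{\mathtt{i}}
\newcommand{\jjj}{\mathtt{j}}
\newcommand{\kkk}{\mathtt{k}}
\newcommand{\uuu}{\mathtt{u}}
\newcommand{\bbb}{\mathtt{b}}
\newcommand{\ccc}{\mathtt{c}}
\newcommand{\ppp}{\mathtt{p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\fii}{\varphi}
\newcommand{\roo}{\varrho}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\dimh}{dim_H}
\DeclareMathOperator{\diam}{diam}
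\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Quasisymmetric rigidity of typical planar self-affine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a rigidity theorem for dominated, strongly irreducible and strongly separated planar self-affine sets of dimension larger than one whose projections along the Furstenberg directions have interior points. For matrices of norm less than $\frac12$ and almost every choice of translations, such a set $X$ is quasisymmetrically equivalent to another set of this kind only if the two are locally affine copies of each other. The projections are allowed to have gaps. Furthermore, for almost every system in an open set of parameters, we show that every quasisymmetric self-map of $X$ is locally affine, and that the quasisymmetry group of $X$ is the Higman--Thompson group.
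\end{abstract}

\maketitle

\section{Introduction}

Our aim is to classify planar self-affine sets up to quasisymmetric mappings, and to determine the mappings themselves. Informally, we work with sets whose construction pieces are disjoint and whose projections along the most contracted directions contain an interval. For self-similar sets with disjoint pieces there is nothing to classify, since all of them are quasisymmetric images of the middle third Cantor set; see \cite{DS}. We show that self-affine sets typically lie at the opposite extreme.

In the literature, the quasisymmetric geometry of self-affine sets has been approached through dimensions. Mackay \cite{Mackay} calculated the conformal Assouad dimension of Gatzouras--Lalley carpets. K\"aenm\"aki, Ojala, and Rossi \cite{KOR} proved that quasisymmetric maps between horizontal carpets are quasi-Lipschitz and hence preserve dimension. B\'ar\'any, K\"aenm\"aki, and Rossi \cite{BKR} went beyond carpets: they proved minimality for the conformal Assouad dimension under a projection condition, which asks the relevant projections to be line segments. Anttila and Rutar \cite{AR} removed this condition in the dominated irreducible case. These results provide numerical invariants, as do the works \cite{BK,RYZ} on the bi-Lipschitz classification of Bedford--McMullen carpets, but they do not recover the set. Full rigidity is known for the standard Sierpi\'nski carpet by Bonk and Merenkov \cite{BM}. Their proof uses families of curves, and our sets contain no curves.

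The tangent sets in \cite{BKR} are combs. Le Donne and Xie \cite{LX} observed that a quasisymmetric map has constant distortion along parallel fibres, and this was applied to combs in \cite{KOR}. We apply the idea before passing to a tangent, following two parallel teeth for the whole length of a construction piece. We then renormalize the map by the construction maps, as was done for self-similar sets in \cite{CP,FM}. In the limit, the renormalized maps satisfy one linear relation, which depends on a Furstenberg direction. The points where teeth end allow us to differentiate this relation with respect to the direction. This gives a second linear relation, and the two relations together define an affine map.

Our first theorem states that, for almost every choice of translations, quasisymmetric equivalence implies local affine equivalence. It does not assume the projection condition. This is the main difficulty, because a tooth with gaps falls apart into fragments which the map can move separately. For an open set of matrix tuples, the assumption on projections holds almost surely. Our second theorem concerns individual maps. On an open set of systems, almost surely every quasisymmetric self-map is locally a composition of construction maps and their inverses. The quasisymmetry group of the Cantor set is then the countable Higman--Thompson group. Groups of this type are known to appear as diffeomorphism groups of Cantor sets \cite{FN}; here no smoothness is assumed.

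The results are stated in Section \ref{sec:main}, after the preliminaries of Section \ref{sec:preli}. Sections \ref{sec:typical}--\ref{sec:affine} prove the first theorem and Section \ref{sec:group} the second.

\section{Preliminaries}\label{sec:preli}

We write $a\lesssim b$ if $a\le Cb$, where $C$ depends only on the systems and the mapping under study, and $a\approx b$ if $a\lesssim b\lesssim a$.

\subsection{Shift space}
Let $N\ge2$, let $\Sigma=\{1,\ldots,N\}^\N$ with the left shift $\sigma$, and let $\Sigma_*$ be the set of finite words. We use the customary notation $|\iii|$, $\iii|_n$, $\iii\jjj$, and $[\iii]$ for length, restriction, concatenation, and cylinder set. The longest common prefix of two words is $\iii\wedge\jjj$. The words $\iii\jjj$ are the \emph{extensions} of $\iii$, and two words are \emph{incomparable} if neither extends the other.

\subsection{Products of matrices}
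Let $\A=(A_1,\ldots,A_N)\in GL_2(\R)^N$ with $\|A_i\|<1$, and put $A_\iii=A_{i_1}\cdots A_{i_n}$. The length, height, and eccentricity of a word are
\[
 \ell(\iii)=\|A_\iii\|,\qquad h(\iii)=\|A_\iii^{-1}\|^{-1},\qquad \tau(\iii)=\ell(\iii)/h(\iii).
\]
The tuple is \emph{dominated} if $\tau(\iii)\gtrsim e^{\kappa|\iii|}$ for some $\kappa>0$, and \emph{strongly irreducible} if it preserves no non-empty finite subset of $\RP$. \emph{From now on all tuples are assumed to have both properties.}

The set $X_F\subset\RP$ of \emph{Furstenberg directions} consists of the images of the rank one matrices in the closure of $\{cA_\iii^{-1}:c\in\R,\ \iii\in\Sigma_*\}$. It is compact, satisfies $A_i^{-1}X_F\subset X_F$, and is infinite. Let $E$ be the set of linear functionals on $\R^2$ of norm one with kernel in $X_F$. For $e\in E$ put $e_\iii=e\circ A_\iii/\|e\circ A_\iii\|\in E$. By \cite[Lemma 2.8]{BKY}, domination gives
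\begin{equation}\label{eq:dom}
 \|e\circ A_\iii\|\approx\ell(\iii),\quad\text{or equivalently}\quad \|A_\iii^{-1}|\Ker(e)\|\approx h(\iii)^{-1},
\end{equation}
for all $e\in E$ and $\iii\in\Sigma_*$. Hence $\ell(\iii\jjj)\approx\ell(\iii)\ell(\jjj)$, and likewise for $h$ and $\tau$. It also follows that $\diam(A_\iii^{-1}X_F)\lesssim\tau(\iii)^{-1}$, and that every non-empty open subset of $X_F$ contains one of the sets $A_\iii^{-1}X_F$.

Let $P(q)=\lim_n\frac1n\log\sum_{|\iii|=n}\ell(\iii)^q$, and let $s$ be the affinity dimension. We have $s>1$ if and only if $P(1)>0$. If $1<s\le2$, then there is a $\sigma$-invariant probability measure $\mu$ with
\begin{equation}\label{eq:gibbs}
 \mu([\iii])\approx\ell(\iii)h(\iii)^{s-1}.
\end{equation}
Similarly, for each $q>0$ there is a probability measure giving $[\iii]$ mass comparable to $\ell(\iii)^qe^{-|\iii|P(q)}$; see \cite{BKM}. Note that $\mu([\iii\jjj])\approx\mu([\iii])\mu([\jjj])$.

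\subsection{Self-affine set}
For $v=(v_1,\ldots,v_N)\in\R^{2N}$ let $\fii_i(x)=A_ix+v_i$ and $\fii_\iii=\fii_{i_1}\circ\cdots\circ\fii_{i_n}$. The coding map $\pi_v\iii=\sum_{n\ge1}A_{\iii|_{n-1}}v_{i_n}$ is linear in $v$, and the \emph{self-affine set} is $X=X^v=\pi_v\Sigma$. We call the sets $X_\iii=\fii_\iii(X)$ cylinders as well.

Suppose that $X$ satisfies the \emph{strong separation condition}, that is, the sets $X_i$ are disjoint. Then $s\le2$, and $\dimh(X)=s$ by B\'ar\'any, Hochman, and Rapaport \cite[Theorem 1.1]{BHR}. We identify $X$ with $\Sigma$, so that $x|_n$ and $x\wedge y$ are defined for points of $X$. By irreducibility, $X$ is not contained in a line, and so $\diam(X_\iii)\approx\diam(e(X_\iii))\approx\ell(\iii)$ for $e\in E$.

Put $h(x,y)=h(x\wedge y)$ and $h(x,x)=0$. This is an ultrametric, and
\begin{equation}\label{eq:ultra}
 x\in X_\iii\text{ and }h(x,y)\le h(\iii)\quad\text{imply}\quad y\in X_\iii.
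\end{equation}
Fix $t\in E$, which we regard as the horizontal coordinate. Splitting a vector $z$ along $\Ker(t_\iii)$ and its orthogonal complement, we see from \eqref{eq:dom} that $|A_\iii z|\approx|t(A_\iii z)|+h(\iii)|z|$. Taking $\iii=x\wedge y$ gives
\begin{equation}\label{eq:metric}
 |x-y|\approx d(x,y):=\max\{|t(x-y)|,h(x,y)\}
\end{equation}
for $x,y\in X$. We use the metric $d$ on $X$. A \emph{$\delta$-chain} is a finite sequence whose consecutive points are at distance at most $\delta$. Since $h$ is an ultrametric, \emph{any two points of a $\delta$-chain satisfy $h(x,y)\le\delta$}, however long the chain is.

\begin{lemma}\label{lem:finite}
There are only finitely many affine maps taking a given non-empty compact open subset of $X$ onto another.
\end{lemma}

\begin{proof}
Such a set $U$ is bounded and not contained in a line, so the affine maps preserving it form a compact group. An infinite compact group of affine maps of the plane has at most one orbit which does not contain an ellipse. This is impossible since $U$ is totally disconnected.
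\end{proof}

\subsection{Projections}
We say that $X$ satisfies the \emph{interior condition} if $e(X)$ has non-empty interior for every $e\in E$. The projection condition of \cite{BKR} implies that every $e(X)$ is an interval, and is thus stronger. We call $X$ \emph{admissible} if it satisfies the strong separation condition and the interior condition, and $s>1$.

\begin{lemma}\label{lem:solid}
If $X$ satisfies the interior condition, then there are words $\bbb,\ccc$ and $c_0>0$ such that, for all $e\in E$ and $\iii\in\Sigma_*$, the set $e(X_{\iii\bbb})$ contains the $c_0\ell(\iii)$-neighbourhood of $\conv e(X_{\iii\bbb\ccc})$.
\end{lemma}

\begin{proof}
The closed sets $\{e\in E:J\subset e(X)\}$, where $J$ is a non-trivial closed interval with rational endpoints, cover $E$. By Baire's theorem, one of them contains a non-empty open set $O$. After shrinking $O$, we find $\ccc$ such that $e(X_\ccc)$ lies in the middle third of $J$ for all $e\in O$. Choose $\bbb$ such that $A_\bbb^{-1}X_F\subset\{\Ker(e):e\in O\}$. Then $e_{\iii\bbb}\in O\cup(-O)$ for all $e$ and $\iii$, and the claim follows from \eqref{eq:dom}.
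\end{proof}

We say that $X$ satisfies the \emph{covering condition} if, for every $e\in E$, each interior point of $\conv e(X)$ is an interior point of $e(X_\iii)\cap e(X_\jjj)$ for some incomparable $\iii$ and $\jjj$. In this case all the sets $e(X_\iii)$ are intervals.

\subsection{Quasisymmetric mappings}
Let $Y$ be another strongly separated self-affine set, defined by maps $\psi_i$. The objects attached to $Y$ are marked with a prime. A homeomorphism $f\colon U\to U'$ between subsets of $X$ and $Y$ is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that
\[
 \frac{d'(fx,fy)}{d'(fx,fz)}\le\eta\biggl(\frac{d(x,y)}{d(x,z)}\biggr)
\]
whenever $x\ne z$. By \eqref{eq:metric}, the Euclidean metrics give the same class. We may assume that $f^{-1}$ has the same $\eta$; see \cite[Chapter 10]{Heinonen}.

Suppose that $U$ and $U'$ are compact and open, and put
\[
 \lambda(x,r)=\sup\{d'(fx,fy):y\in U,\ d(x,y)\le r\}.
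\]
For every $x\in U$ and small $r$ there is $y\in U$ with $r\lesssim d(x,y)\le r$. Comparing with this point, we find a homeomorphism $\omega$ of $[0,\infty)$ such that
\begin{equation}\label{eq:qs}
 \frac{d'(fx,fy)}{\lambda(x,r)}\le\omega\biggl(\frac{d(x,y)}r\biggr)\quad\text{and}\quad
 \frac{d(x,y)}r\le\omega\biggl(\frac{d'(fx,fy)}{\lambda(x,r)}\biggr)
\end{equation}
for all $x,y\in U$ and small $r$. In particular, $d(x,y)\approx r$ if and only if $d'(fx,fy)\approx\lambda(x,r)$.

\section{Main results}\label{sec:main}

The first main theorem is a classification. The exceptional set of translations does not depend on $Y$, and $Y$ is not assumed to be typical or to satisfy the bound on the norms.

\begin{theorem}\label{thm:A}
Let $\A$ be dominated and strongly irreducible with $\max_i\|A_i\|<\frac12$. For Lebesgue almost every $v\in\R^{2N}$ the following holds. Suppose that $X=X^v$ and $Y$ are admissible, and that there is a quasisymmetric homeomorphism between non-empty open subsets of $X$ and $Y$. Then there is an invertible affine map taking a non-empty open subset of $X$ onto an open subset of $Y$.
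\end{theorem}

The converse is trivial. The local quasisymmetric, bi-Lipschitz, and affine classifications therefore coincide. For a large class of tuples, the interior condition need not be checked.

\begin{corollary}\label{cor:A}
Suppose in addition that $P(3)>0$. Then, for almost every $v$ such that $X^v$ satisfies the strong separation condition, $X^v$ is admissible, and up to affine conjugacy only countably many systems define an admissible set quasisymmetrically equivalent to $X^v$. For almost every pair $(v,w)$ of strongly separated parameters, $X^v$ and $X^w$ are not quasisymmetrically equivalent.
\end{corollary}

Both results are proved in Section \ref{sec:affine}. Irreducibility is needed. If all the $A_i$ equal the same dominated diagonal matrix, then \eqref{eq:metric} remains true and $d$ does not depend on the vertical translations. For $N\ge3$, a single bi-Lipschitz class then contains uncountably many non-conjugate systems.

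The second main theorem, proved in Section \ref{sec:group}, describes all the mappings. The \emph{Higman--Thompson group} $V_N$ is the group of homeomorphisms of $\Sigma$ which locally replace one prefix by another.

\begin{theorem}\label{thm:B}
Let $X$ be a dominated planar self-affine set satisfying the strong separation condition and the covering condition. Suppose that the $6N$ coefficients of the maps $\fii_i$ are algebraically independent over $\mathbb{Q}$. Then every quasisymmetric homeomorphism between open subsets of $X$ agrees, near each point, with a map $\fii_\jjj\circ\fii_\iii^{-1}\colon X_\iii\to X_\jjj$. In particular, the group of quasisymmetric self-homeomorphisms of $X$ is $V_N$.
\end{theorem}

Algebraic independence holds for almost every system and implies strong irreducibility. We do not prove that $s>1$ alone suffices in Theorem \ref{thm:A}, and we describe individual maps only under the covering condition.

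\begin{example}
(1) Let $N=20$, let each $A_i$ be close to $\diag(\frac25,\frac1{100})$, and let $v_i$ be close to $(a_i,\frac{i}{20})$. The tuple is dominated and generically strongly irreducible, and the set is strongly separated. Since $20(\frac25)^3>1$, we have $P(3)>0$, so Corollary \ref{cor:A} applies. If $a_1=0$ and $a_i=1$ for $i\ge2$, then $e(X)$ has gaps for every $e\in E$, and the projection condition fails.

(2) Let $N\ge2$ and consider the maps $(x,y)\mapsto(\frac23x+a_i,\frac{y}{2N}+\frac iN)$, where $a_i\in\{0,\frac13\}$ and both values occur. All nearby systems are dominated and strongly separated, and their Furstenberg directions are almost vertical. We check the covering condition.

Take $e\in E$ close to the first coordinate and normalize $\conv e(X)$ to be $[0,1]$. The endpoints of each $\conv e(X_i)$ are within $0.01$ of those of $[0,\frac23]$ or $[\frac13,1]$. These intervals cover $[0,1]$, and the same holds inside every cylinder, so $e(X)=[0,1]$. A point $\xi\in[0.35,0.65]$ is interior to two of the intervals. A point $0<\xi<0.35$ is interior to an interval which contains $0$, and its normalized position there lies between $1.4\xi$ and $0.54$. After finitely many such steps it reaches $[0.35,0.65]$. The case $\xi>0.65$ is symmetric.

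Thus the quasisymmetry group is $V_N$ for almost every nearby system. For $N=2$ this is Thompson's group $V$.
\end{example}

\section{Typical translations}\label{sec:typical}

In this section we collect the properties of $v$ which we need. Let $a=\max_i\|A_i\|<\frac12$ and $1<s\le2$, and fix $t\in E$. We begin with the transversality estimate of Falconer \cite{Falconer} and Solomyak \cite{Solomyak}.

\begin{lemma}\label{lem:trans}
Let $e\in E$, $\kkk\in\Sigma_*$, and let $i\ne j$ be letters. There is $w\in\R^{2N}$ with $|w|\le2$ such that $e(\pi_wx-\pi_wy)$ is positive and comparable to $\ell(\kkk)$ for all $x\in[\kkk i]$ and $y\in[\kkk j]$.
\end{lemma}

\begin{proof}
Let $z$ be a unit vector with $e_\kkk(z)=1$. Put $w_i=z$ and $w_j=-z$, and let the other components vanish. Then $\pi_wx-\pi_wy=A_\kkk(2z+z')$, where $|z'|\le2a/(1-a)<2$. Now use \eqref{eq:dom}.
\end{proof}

Let $\rho_e$ be the density of the image of $\mu$ under $e\circ\pi_v$, with $\|\rho_e\|_2=\infty$ if it does not exist, and put
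\[
 a_n=\sum_{|\iii|=n}\mu([\iii])\|\rho_{t_\iii}\|_2^2.
\]

\begin{lemma}\label{lem:L2}
For almost every $v$, the averages $\frac1n\sum_{k\le n}a_k$ are bounded along an infinite set $\mathcal N\subset\N$. If $X^v$ is also strongly separated, then $\mu$ vanishes on all subsets of $X^v$ of Hausdorff dimension less than $s$.
\end{lemma}

\begin{proof}
Let $B\subset\R^{2N}$ be a ball. By Lemma \ref{lem:trans}, the set of $v\in B$ with $|e(\pi_vx-\pi_vy)|\le r$ has measure $\lesssim r/\ell(x\wedge y)$. Fatou's lemma and \eqref{eq:gibbs} give, uniformly in $e\in E$,
\[
 \int_B\|\rho_e\|_2^2\dd v\lesssim\sum_{\iii\in\Sigma_*}\frac{\mu([\iii])^2}{\ell(\iii)}\approx\sum_{\iii\in\Sigma_*}\mu([\iii])h(\iii)^{s-1}<\infty.
\]
So $\int_Ba_n\dd v\lesssim1$. Another use of Fatou's lemma gives the first claim. Moreover, $\sum_nn^{-2}a_n<\infty$ for almost every $v$.

Let $\iii=x|_n$. By \eqref{eq:ultra} and \eqref{eq:gibbs}, the ball with centre $x$ and radius $h(\iii)$ has measure $\lesssim h(\iii)^sm_n(x)$, where $m_n(x)$ is the Hardy--Littlewood maximal function of $\rho_{t_\iii}$ at $t_\iii(\fii_\iii^{-1}x)$. The maximal theorem gives $\int m_n\dd\mu\lesssim a_n$. Hence, almost surely, $m_n(x)\le n^2$ for all large $n$. The lower local dimension of $\mu$ is therefore at least $s$ almost everywhere.
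\end{proof}

If $x$ has law $\mu$, then $\Ker(t_{x|_k})\in A_\iii^{-1}X_F$, where $\iii$ consists of the last $n$ letters of $x|_k$. By shift invariance and the contraction of these sets, the law of $\Ker(t_{x|_k})$ converges weakly to a measure $\mu_F$ on $X_F$ which does not depend on $v$.

This measure has no atoms. Indeed, choose words $\jjj_1,\jjj_2$ of equal length such that the sets $A_{\jjj_k}^{-1}X_F$ are disjoint. For any $\iii$, a given direction $V$ lies outside at least one of the sets $A_{\jjj_k\iii}^{-1}X_F$. Hence $\sum\{\mu([\iii]):|\iii|=n,\ V\in A_\iii^{-1}X_F\}$, which bounds $\mu_F(\{V\})$, decays exponentially.

Call $V\in X_F$ \emph{clean} if the following holds for both $e\in E$ with kernel $V$. Whenever $\iii$ and $\jjj$ are incomparable and $\xi=\min e(X_\iii)$ belongs to $e(X_\jjj)$, for every $\uuu\in\Sigma_*$ and $\delta>0$ there is an extension $\kkk$ of $\jjj$ with
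\begin{equation}\label{eq:clean}
 \dist(\xi,e(X_{\kkk\uuu}))<\delta\ell(\kkk).
\end{equation}
We will take $\uuu=\bbb\ccc$ and $\delta=c_0$. By Lemma \ref{lem:solid}, the endpoint $\xi$ is then an interior point of $e(X_\jjj)$, and stays so when $e$ is perturbed in $E$. The next proof is a density argument in the parameter, in the spirit of \cite{PSS}.

\begin{lemma}\label{lem:clean}
For almost every $v$, $\mu_F$-almost every direction is clean.
\end{lemma}

\begin{proof}
Fix $\iii,\jjj,\uuu$ and a rational $\delta$. The pairs $(v,e)$ for which the requirement fails form a closed set. By Fubini's theorem, it suffices to show that for fixed $e$ the bad $v$ form a null set.

Take $w$ from Lemma \ref{lem:trans} for the word $\iii\wedge\jjj$ and the next letters of $\iii$ and $\jjj$. On a line $\{v+rw\}$ consider, for $y\in[\jjj]$, the function
\[
 \Delta_y(r)=\min_{x\in[\iii]}e(\pi_{v+rw}x-\pi_{v+rw}y).
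\]
It is a minimum of affine functions with slopes comparable to $\ell(\iii\wedge\jjj)$. So it is increasing and bi-Lipschitz, uniformly in $y$. If $r_0$ is bad, then $\Delta_y(r_0)=0$ for some $y$. Let $\kkk=y|_n$ and $z\in[\kkk\uuu]$. Then $|\Delta_z(r_0)|=O(\ell(\kkk))$. Hence, within distance $O(\ell(\kkk))$ of $r_0$, there is an interval of length comparable to $\delta\ell(\kkk)$ on which $|\Delta_z|<\delta\ell(\kkk)$, and so on which \eqref{eq:clean} holds. The constants do not depend on $n$. Thus the bad set on the line has no density points.
\end{proof}

The last observation follows the Fourier method of Peres and Schlag \cite{PS}.

\begin{lemma}\label{lem:interior}
If $P(3)>0$, then $X^v$ satisfies the interior condition for almost every $v$.
\end{lemma}

\begin{proof}
Choose $q>3$ with $P(q)>0$, and a probability measure $\nu$ with $\nu([\iii])\approx\ell(\iii)^qe^{-|\iii|P(q)}$. The first estimate in \eqref{eq:dom}, and with it Lemma \ref{lem:trans}, holds for $e$ in a finite union $E_0$ of arcs which is a neighbourhood of $E$. Put $\Phi_v(r,e)=\int\exp(-ire(\pi_vx))\dd\nu(x)$, and let $\chi\ge0$ be smooth with compact support. For $r\ge1$ and $e\in E_0$, the decay of $\hat\chi$ gives
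\[
 \int|\Phi_v(r,e)|^2\chi(v)\dd v\lesssim\iint(r\ell(x\wedge y))^{-q}\dd\nu(x)\dd\nu(y)\lesssim r^{-q}\sum_\iii\frac{\nu([\iii])^2}{\ell(\iii)^q}\lesssim r^{-q}.
\]
The same bound holds for $r^{-1}\partial_e\Phi_v$, since then $\chi$ is only multiplied by a quadratic polynomial in $v$ with bounded coefficients. From $\sup_{E_0}|\Phi_v|^2\lesssim\int_{E_0}(|\Phi_v|^2+|\Phi_v||\partial_e\Phi_v|)\dd e$ we obtain
\[
 \int\sup_{e\in E_0}|\Phi_v(r,e)|\chi(v)\dd v\lesssim r^{(1-q)/2},
\]
which is integrable over $r\ge1$. So, for almost every $v$, all the measures $e\pi_v\nu$ with $e\in E$ have continuous densities.
\end{proof}

\section{Parallel teeth}\label{sec:teeth}

Let $f\colon U\to U'$ be a quasisymmetric homeomorphism between non-empty compact open subsets of strongly separated sets $X$ and $Y$. Words are understood to be long enough for their cylinders to lie in $U$ or $U'$. The following proposition is the geometric core of the paper.

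\begin{proposition}\label{prop:teeth}
There are $R\ge1$ and $\eps_0>0$ with the following property. Let $\iii_1,\iii_2$ be incomparable, let $\kkk=\iii_1\wedge\iii_2$ be long, and suppose that $h(\iii_1),h(\iii_2)\le\eps_0h(\kkk)$. Let $J\subset t(X_{\iii_1})\cap t(X_{\iii_2})$ be a closed interval with $|J|\ge3Rh(\kkk)$, and let $Z$ be the set of $x\in X_{\iii_1}$ with $t(x)$ in the middle third of $J$. Then there is a word $\jjj$ such that
\[
 fx\wedge f\tilde x=\jjj\quad\text{whenever } x\in Z,\ \tilde x\in X_{\iii_2},\text{ and }t(x)=t(\tilde x).
\]
Moreover, $\tau'(\jjj)\gtrsim|J|/h(\kkk)$, and with $D=h'(\jjj)/h(\kkk)$,
\begin{alignat}{2}
 |t'(fx-fy)|+Dh(\kkk)&\approx D\bigl(|t(x-y)|+h(\kkk)\bigr),&\qquad& x,y\in Z,\label{eq:coarse}\\
 \lambda(x,r)&\approx Dr,&& x\in Z,\ h(\kkk)\le r\le|J|.\label{eq:window}
\end{alignat}
\end{proposition}

\begin{proof}
Write $r_0=h(\kkk)$ and fix a pair $x,\tilde x$ as above. Then $d(x,\tilde x)=r_0$, so $\Delta:=d'(fx,f\tilde x)\approx\lambda(x,r_0)$. Put $\zeta=t(x)$. For each $\xi$ with $|\xi-\zeta|\le Rr_0$, choose $x_\xi\in X_{\iii_1}$ with $t(x_\xi)=\xi$, taking $x_\zeta=x$, and let $y_\xi=fx_\xi$. We fix $R$ with $\eta(1/R)\le\frac14$, so that $d'(y_\xi,y_\zeta)\ge4\Delta$ when $|\xi-\zeta|=Rr_0$. Let $\delta=1/(10\eta(1))$, and note that $\eta(1)\ge1$. By \eqref{eq:qs}, we can fix $\eps_0$ such that $\eta(\eps_0)\le\delta$ and
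\[
 d'(y_\xi,y_{\tilde\xi})\le\delta\Delta\quad\text{whenever}\quad|\xi-\tilde\xi|\le\eps_0r_0.
\]
The points $y_\xi$ are joined by $\delta\Delta$-chains, so $h'(y_\xi,y_{\tilde\xi})\le\delta\Delta$ for all $\xi,\tilde\xi$.

We claim that
\begin{equation}\label{eq:vertical}
 h'(fx,f\tilde x)\ge\Delta/\eta(1).
\end{equation}
Suppose not. Then $h'(y_\xi,f\tilde x)<\Delta/\eta(1)$ for all $\xi$. On the other hand, $d(x_\xi,\tilde x)\ge d(x,\tilde x)$ gives $d'(y_\xi,f\tilde x)\ge\Delta/\eta(1)$. Hence $|t'(y_\xi-f\tilde x)|\ge\Delta/\eta(1)$. As the steps are smaller than this, $t'(y_\xi-f\tilde x)$ has constant sign, say positive. Thus $t'(y_\xi-y_\zeta)\ge-\Delta$ for all $\xi$, and therefore $t'(y_\xi-y_\zeta)\ge4\Delta$ at both endpoints $\xi=\zeta\pm Rr_0$.

It follows that there are $\xi_-<\zeta<\xi_+$ with $|t'(y_{\xi_\pm}-y_\zeta)-2\Delta|\le\delta\Delta$. Then $d'(y_{\xi_-},y_{\xi_+})\le2\delta\Delta$ and $d'(y_{\xi_-},y_\zeta)\ge\Delta$. The latter forces $\zeta-\xi_->\eps_0r_0$, so $d(x_{\xi_-},x_\zeta)\le d(x_{\xi_-},x_{\xi_+})$. Quasisymmetry now gives $\Delta\le2\eta(1)\delta\Delta$, which is false. This proves \eqref{eq:vertical}.

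If the pair $x,\tilde x$ is replaced by another one at horizontal distance at most $\eps_0r_0$, then both images move by at most $\delta\Delta<h'(fx,f\tilde x)$. So $fx\wedge f\tilde x$ does not change. By connectedness of the middle third of $J$, this word is a constant $\jjj$. Consequently $f(Z)\subset Y_\jjj$, and $\lambda(x,r_0)\approx h'(\jjj)=Dr_0$ for all $x\in Z$.

Join $x,y\in Z$ by an $r_0$-chain in $Z$ with $O(1+|t(x-y)|/r_0)$ steps. The steps of the image chain are $O(Dr_0)$, which gives the upper bound in \eqref{eq:coarse}. From the image chain we can select $O(1+|t'(fx-fy)|/(Dr_0))$ points which lead from $fx$ to $fy$ in horizontal steps $O(Dr_0)$. They all lie in $Y_\jjj$, so these steps are $O(Dr_0)$ in the metric $d'$ too. By \eqref{eq:qs}, their preimages make steps $O(r_0)$. This gives the lower bound.

Now \eqref{eq:window} follows by taking $y\in Z$ with $|t(x-y)|\approx r$. Finally, $\ell'(\jjj)\gtrsim\diam f(Z)\approx D|J|$.
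\end{proof}

For the rest of the section, $X$ and $Y$ are admissible. Given a constant $C_0$, we call $\iii$ \emph{regular} if there is a word $\jjj$ such that $f(X_\iii)\subset Y_\jjj$ and, with $D=h'(\jjj)/h(\iii)$,
\begin{equation}\label{eq:regular}
 C_0^{-1}Dr\le\lambda(x,r)\le C_0Dr\quad\text{for all }x\in X_\iii\text{ and }h(\iii)\le r\le\ell(\iii).
\end{equation}
We fix one such $\jjj$ and call it the \emph{target} of $\iii$. As $\diam f(X_\iii)\approx D\ell(\iii)$, we have
\begin{equation}\label{eq:target}
 \tau'(\jjj)\gtrsim\tau(\iii).
\end{equation}

\begin{lemma}\label{lem:regular}
For suitable $C_0$ and $K_0$, every long word has a regular extension by at most $K_0$ letters.
\end{lemma}

\begin{proof}
Choose $M$ such that adding $M$ letters to a word multiplies its height by at most $\eps_0$. Let $\uuu$ be long. For each word $\kkk$ of length $n$, take an interval of radius $c_0\ell(\uuu\kkk)/2$ centred in $t(X_{\uuu\kkk\bbb\ccc})$. These intervals lie in an interval of length $O(\ell(\uuu))$, and their total length is $\gtrsim\ell(\uuu)\sum_{|\kkk|=n}\ell(\kkk)$. Since $P(1)>0$, we can fix $n$, independently of $\uuu$, so that some point $\xi$ lies in more than $N^M$ of them. Two of the corresponding words $\kkk_1,\kkk_2$ differ within their first $n-M$ letters.

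By Lemma \ref{lem:solid}, Proposition \ref{prop:teeth} applies to $\iii_1=\uuu\kkk_1\bbb$, $\iii_2=\uuu\kkk_2\bbb$, and an interval $J$ centred at $\xi$ with $|J|\approx\ell(\uuu)$. Extend $\iii_1$ by boundedly many letters to a word $\iii$ with $X_\iii\subset Z$. Then $h(\iii)\approx h(\iii_1\wedge\iii_2)$ and $\ell(\iii)\approx|J|$, so \eqref{eq:window} shows that $\iii$ is regular.
\end{proof}

The inequality \eqref{eq:target} goes in one direction only: a whole tooth of $X$ might be mapped into a short fragment of a tooth of $Y$. We rule this out by a dimension argument.

Call $n$ a \emph{$K$-good} level of $x$ if $x|_m$ is regular for some $n\le m\le n+K$. By Lemma \ref{lem:regular}, for large $n$ the $\mu$-probability that $n$ is not $K$-good, conditioned on $x|_n$, is at most a number $p_K$ which tends to zero as $K\to\infty$. Let $B(K,\theta)$ be the set of $x\in U$ for which the levels that are not $K$-good have upper density greater than $\theta$.

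\begin{lemma}\label{lem:good}
\begin{enumerate}
\item For every $\theta>0$ and all large $K$, $\mu(B(K,\theta))=0$ and $\dimh B(K,\theta)<s$.
\item If $\theta$ is small and $x\in U\setminus B(K,\theta)$, then $\lambda(x,r)=r^{1+o(1)}$ as $r\to0$. In particular, $f$ preserves the Hausdorff dimension of subsets of $U\setminus B(K,\theta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Split the levels into blocks of length $L$, and call a block bad if it contains no regular prefix of $x$. If $K\ge2L$ and $x\in B(K,\theta)$, then for infinitely many $m$ at least $\theta m/2$ of the first $m$ blocks are bad. The words of length $mL$ with this property have total measure $O(2^mp_{L-1}^{\theta m/2})$, which is $O(e^{-m})$ if $L$ is large. This gives $\mu(B(K,\theta))=0$. Cover each $X_\iii$ by $O(\tau(\iii))$ sets of diameter $O(h(\iii))$. By \eqref{eq:gibbs}, the $(s-\kappa)$-dimensional cost is $O(\mu([\iii])h(\iii)^{-\kappa})$. The total cost is summable over $m$ for small $\kappa>0$.

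(2) For a regular $x|_n$, let $D_n$ be the factor in \eqref{eq:regular}. If $n$ is large, there is a regular $x|_m$ with $(1-4\theta)n\le m\le(1-\theta)n$. Then $h(x|_m)/h(x|_n)\le e^{O(\theta n)}\le\tau(x|_n)$ for small $\theta$, by domination. So $r=h(x|_m)$ is allowed in \eqref{eq:regular} for both words, and $D_n\approx D_m$. Iterating, we get $|\log D_n|=O(\log n)$, and the ranges in \eqref{eq:regular} cover all small $r$. This proves the estimate. It says that $d'(fx,fy)=d(x,y)^{1+o(1)}$ as $y\to x$. The last claim follows by splitting the set into countably many parts on which the estimate, with a given error in the exponent, is uniform.
\end{proof}

The proof of (1) also shows that the points whose coding contains a given word only finitely often form a set of dimension less than $s$.

From now on, assume that $X$ satisfies the conclusions of Lemma \ref{lem:L2}. Given a constant $C_1$, call a regular word $\iii$ with target $\jjj$ \emph{balanced} if $\tau'(\jjj)\le C_1\tau(\iii)$.

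\begin{lemma}\label{lem:balanced}
We have $s'\le s$. There are $C_1,c_1>0$ such that, for $\mu$-almost every $x\in U$, the set of $n$ for which $x|_n$ is balanced has lower density at least $c_1$.
\end{lemma}

\begin{proof}
Let $\theta$ be small and $K$ large. Write $B=B(K,\theta)$, and let $B'\subset U'$ be the corresponding set for $f^{-1}$. Since $\dimh(U')=s'$, Lemma \ref{lem:good} applied to $f^{-1}$ gives $s'=\dimh(U'\setminus B')\le\dimh(U)=s$. Also $\dimh(f^{-1}(B')\setminus B)\le\dimh(B')<s$. By Lemma \ref{lem:L2}, $\mu$-almost every $x\in U$ therefore satisfies $x\notin B$ and $fx\notin B'$.

Fix such a point. For each large $n$, let $n'$ be the first level with $h'((fx)|_{n'})\le\lambda(x,h(x|_n))$. We have $n'=O(n)$, and by \eqref{eq:qs} each $n'$ comes from $O(1)$ values of $n$. These bounds do not depend on $\theta$ or $K$. So we can choose $\theta$ such that, for a set of $n$ of lower density at least $\frac12$, the level $n$ is $K$-good for $x$ and $n'$ is $K$-good for $fx$.

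For such an $n$, let $\iii$ and $\iii'$ be the resulting regular prefixes of $x$ and $fx$, and let $\jjj$ and $\jjj'$ be their targets. The words $\jjj$ and $\iii'$ are prefixes of $fx$ with heights comparable to $\lambda(x,h(x|_n))$. The words $\iii$ and $\jjj'$ are prefixes of $x$ with heights comparable to $h(x|_n)$. Hence, by \eqref{eq:target} for $f^{-1}$,
\[
 \tau'(\jjj)\approx\tau'(\iii')\lesssim\tau(\jjj')\approx\tau(\iii),
\]
with constants depending on $K$. We may take $c_1=1/(2K+2)$.
\end{proof}

Finally, we straighten the horizontal part of $f$. Call $\iii$ \emph{$\eps$-flat} if there is an affine $g\colon\R\to\R$ such that $|t'(fx)-g(t(x))|\le\eps\diam f(X_\iii)$ for all $x\in X_\iii$.

\begin{lemma}\label{lem:flat}
For every $\eps>0$, as $n\to\infty$ along $\mathcal N$,
\[
 \frac1n\sum_{k\le n}\mu(\{x\in U:x|_k\text{ is not $\eps$-flat}\})\to0.
\]
\end{lemma}

\begin{proof}
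We use the following consequence of Dorronsoro's theorem \cite{Dorronsoro}. Let $g$ be a $1$-Lipschitz function on $\R$, and call $(\xi,r)$ bad if $g$ is not within $\delta r$ of any affine function on $[\xi-r,\xi+r]$. Then for every interval $I$ the bad pairs in $I\times(0,|I|)$ have measure at most $C(\delta)|I|$ with respect to $\dd\xi\dd r/r$.

Fix $M$, and let $\iii$ be a regular word which is long in terms of $M$ and $\eps$. By \eqref{eq:regular}, we have $|t'(fx-fy)|\lesssim D(|t(x-y)|+h(\iii))$ on $X_\iii$. Hence there is a function $g$ with bounded Lipschitz constant such that $|D^{-1}t'(fx)-g(t(x))|\lesssim h(\iii)$ on $X_\iii$. If $\kkk$ extends $\iii$ by at most $M$ letters, then $\diam f(X_\kkk)\approx D\ell(\kkk)$, while $h(\iii)$ is negligible compared with $\eps\ell(\kkk)$. So if $\kkk$ is not $\eps$-flat and $x\in X_\kkk$, then $(t(x),r)$ is bad for a constant multiple of $g$, with $\delta\approx\eps$, whenever $\diam(X_\kkk)\le r\le2\diam(X_\kkk)$.

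Each $r$ arises in this way from boundedly many prefixes of $x$. Thus the number of non-flat words among $x|_{|\iii|},\ldots,x|_{|\iii|+M}$ is at most $b(t(x))$, where $0\le b\le M+1$ and $\int b\dd\xi\le C(\eps)\ell(\iii)$. Conditioned on $X_\iii$, the density of $t(x)$ is comparable to a rescaled copy of $\rho_{t_\iii}$. By the Cauchy--Schwarz inequality, the conditional expectation of this number is at most $C(\eps)\sqrt M\|\rho_{t_\iii}\|_2$, after increasing $C(\eps)$.

Apply this to the first regular prefix of $x$ with length in $[k,k+K]$. For large $k$, the expected number of non-flat levels in $[k,k+M]$ is at most
\[
 K+(M+1)p_K+C(\eps)\sqrt M\sum_{m=k}^{k+K}a_m^{1/2}.
\]
Divide by $M$ and average over $k\le n-K-M$. Then let $n\to\infty$ along $\mathcal N$, next $M\to\infty$, and last $K\to\infty$.
\end{proof}

\section{Affine equivalence}\label{sec:affine}

We keep the assumptions of the previous section, and suppose also that $\mu_F$-almost every direction is clean.

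\subsection{Charts and their limits}
Let $\iii$ be a long balanced $\eps$-flat word with target $\jjj$, where $\eps$ is small. Its \emph{chart} is the map $F=\psi_\jjj^{-1}\circ f\circ\fii_\iii\colon X\to Y$. Put $\tau=\tau(\iii)\approx\tau'(\jjj)$ and $e'=t'_\jjj$. Since $\diam f(X_\iii)\approx\ell'(\jjj)$ is much larger than $h'(\jjj)$, we have $\diam e'(F(X))\approx1$. Flatness therefore gives a multiple $e$ of $t_\iii$ with $\|e\|\approx1$, and a bounded number $\beta$, such that, after multiplying $\eps$ by a constant,
\begin{equation}\label{eq:C1}
 |L(x,Fx)|\le\eps\text{ for }x\in X,\quad\text{where}\quad L(x,y)=e'(y)-e(x)-\beta.
\end{equation}
We equip $X$ and $Y$ with the metrics
\[
 \roo(x,y)=\max\{\tau|e(x-y)|,h(x,y)\},\qquad\roo'(x,y)=\max\{\tau|e'(x-y)|,h'(x,y)\}.
\]
Then $d(\fii_\iii x,\fii_\iii y)\approx h(\iii)\roo(x,y)$, and similarly in $Y$. By \eqref{eq:qs}, \eqref{eq:regular}, and \eqref{eq:ultra}, there are $r_0>0$ and a new $\omega$, common to all charts, such that $\roo'(Fx,Fy)\le\omega(\roo(x,y))$ and
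\begin{equation}\label{eq:C2}
 \text{if }y\in Y\text{ and }\roo'(Fx,y)\le r\le r_0,\text{ then }y=F\tilde x\text{ with }\roo(x,\tilde x)\le\omega(r).
\end{equation}

Chains yield the following two principles.
\begin{itemize}
\item[(A)] Let $[\xi_1,\xi_2]\subset e(X_\kkk)$, and let $x\in X_\kkk$ with $e(x)\in[\xi_1,\xi_2]$. For every $y\in Y$ with $e'(y)-\beta\in[\xi_1+\eps,\xi_2-\eps]$ there is $\tilde x\in X_\kkk$ with $\roo'(F\tilde x,y)\le\max\{\omega(h(\kkk)),h'(Fx,y)\}$.
\item[(B)] Let $[\xi_1,\xi_2]\subset e'(Y_\kkk)$ and $h'(\kkk)\le r_0$. If $W=\{y\in Y_\kkk:e'(y)\in[\xi_1,\xi_2]\}$ meets $F(X)$, then $W\subset F(X)$, and any two points of $F^{-1}(W)$ are joined in this set by an $\omega(h'(\kkk))$-chain.
\end{itemize}
For (A), take an $h(\kkk)$-chain in $X_\kkk$ which passes through $x$ and runs from $\xi_1$ to $\xi_2$. Its image is an $\omega(h(\kkk))$-chain through $Fx$, which crosses the value $e'(y)$ by \eqref{eq:C1}. For (B), apply \eqref{eq:C2} step by step along an $h'(\kkk)$-chain in $W$.

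A \emph{limit} is a pair $(\Gamma,L)$ obtained from a sequence of charts with $|\iii|\to\infty$ and $\eps\to0$. Here $\Gamma\subset X\times Y$ is the Hausdorff limit of the graphs and $L$ is the limit of the functions in \eqref{eq:C1}. Thus $L=0$ on $\Gamma$. We do not claim that $\Gamma$ is a graph. The limits form a compact metric space. We call $\Ker(e)$ the \emph{direction} of the limit.

\begin{lemma}\label{lem:sequence}
There are limits $(\Gamma_n,L_n)\to(\Gamma,L)$ such that the direction of $(\Gamma,L)$ is clean and differs from that of every $(\Gamma_n,L_n)$.
\end{lemma}

\begin{proof}
Let $\mathcal V$ be the compact set of directions of limits, and let $O$ be a closed neighbourhood of it. For small $\eps$, all long balanced $\eps$-flat words $\iii$ have $\Ker(t_\iii)\in O$. Lemmas \ref{lem:balanced} and \ref{lem:flat}, together with the weak convergence defining $\mu_F$, give $\mu_F(O)\ge c_1\mu(U)$. So $\mu_F(\mathcal V)>0$. As $\mu_F$ has no atoms, $\mathcal V$ contains uncountably many clean directions. Choose one limit for each of them. This uncountable set contains one of its accumulation points.
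\end{proof}

\subsection{Ends of teeth}
Fix a word $\ppp=\ppp_0\bbb\ccc$, where $\ppp_0$ is so long that $\omega(h(\ppp_0\bbb))\le r_0$. By Lemma \ref{lem:solid}, the tooth $X_{\ppp_0\bbb}$ projects onto a definite neighbourhood of the projection of $X_\ppp$. The next proposition says that in a clean direction the end of a tooth is mapped to the end of a tooth, even when the tooth is broken near its end.

\begin{proposition}\label{prop:ends}
Let $(\Gamma_0,L_0)$ be a limit with clean direction, and let $\iii$ extend $\ppp$. There is $m_0$ such that the following holds for all $m\ge m_0$ and all limits $(\Gamma,L)$ close enough to $(\Gamma_0,L_0)$. There is a word $\jjj$ of length $m$ such that $\Gamma\cap(X_\iii\times Y_\jjj)\ne\emptyset$ and
\begin{equation}\label{eq:ends}
 \min e'(Y_\jjj)=\min e(X_\iii)+\beta.
\end{equation}
\end{proposition}

\begin{proof}
Choose $r\le r_0$ with $\omega(r)\le h(\iii)$. Next choose $M\ge|\iii|$ such that $\omega(h(\kkk))\le r$ whenever $|\kkk|=M$. By cleanness and Lemma \ref{lem:solid}, there is $\theta>0$ such that the following holds for every $e$ with kernel in $X_F$ which is close to the functional $e_0$ of $L_0$. With $\xi=\min e(X_\iii)$ and $I=[\xi-\theta,\xi+\theta]$, we have $I\subset e(X_{\ppp_0\bbb})$, and for each $\kkk$ of length $M$ not extending $\iii$,
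\begin{equation}\label{eq:dichotomy}
 \text{either}\quad I\subset e(X_\kkk)\quad\text{or}\quad I\cap e(X_\kkk)=\emptyset.
\end{equation}
Finally, choose $m_0$ such that the cylinders of $Y$ of level at least $m_0$ have height at most $r$ and Euclidean diameter at most $\theta/4$.

Consider a chart $F$ with such an $e$ and with $\eps<\theta/4$. Let $x\in X_\iii$ satisfy $e(x)=\xi$, and let $\jjj=(Fx)|_m$. We claim that
\[
 |\min e'(Y_\jjj)-\xi-\beta|\le\eps.
\]
By \eqref{eq:C1}, the only way this can fail is that some $y\in Y_\jjj$ has $e'(y)-\beta<\xi-\eps$. Note that $e'(y)-\beta\ge\xi-\theta/2$. By (A) for the tooth $X_{\ppp_0\bbb}$, the point $y$ is within $\roo'$-distance $r_0$ of $F(X)$. So $y=Fx_1$ for some $x_1\in X$, by \eqref{eq:C2}.

Now \eqref{eq:C1} gives $\xi-\theta\le e(x_1)<\xi$. Hence $\kkk=x_1|_M$ does not extend $\iii$, and $I\subset e(X_\kkk)$ by \eqref{eq:dichotomy}. Applying (A) to $X_\kkk$, the point $x_1$, and the target $Fx$, we find $x_2\in X_\kkk$ with $\roo'(Fx_2,Fx)\le r$. By \eqref{eq:C2}, $\roo(x,x_2)\le h(\iii)$, and so $x_2\in X_\iii$ by \eqref{eq:ultra}. This contradicts $X_\kkk\cap X_\iii=\emptyset$ and proves the claim.

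Apply the claim to charts converging to $(\Gamma,L)$, and pass to a subsequence along which $\jjj$ is constant.
\end{proof}

We can now differentiate. The following lemma is independent of the preceding constructions and will be used again in Section \ref{sec:group}.

\begin{lemma}\label{lem:diff}
Let $\Gamma\subset X\times Y$ be closed and $\ppp\in\Sigma_*$. Let $L_n(x,y)=e_n'(y)-e_n(x)-\beta_n$, with $\|e_n'\|=1$, converge to a function $L$ which vanishes on $\Gamma$. Assume that $L_n\ne L$ and that $(L_n-L)/\|L_n-L\|$ converges. Suppose that for every $x\in X_\ppp$ there are compact sets $S\ni x$ and $T$ of arbitrarily small diameters such that $\Gamma\cap(S\times T)\ne\emptyset$ and
\[
 \min e_n'(T)=\min e_n(S)+\beta_n\quad\text{for infinitely many }n.
\]
Then there is an affine map $G$ with $(x,Gx)\in\Gamma$ for all $x\in X_\ppp$.
\end{lemma}

\begin{proof}
Write the limit of $(L_n-L)/\|L_n-L\|$ as $\dot L(x,y)=\dot e'(y)-\dot e(x)-\dot\beta$. The assumed identity holds also for $L$, by continuity. For every $y\in T$,
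\[
 |\min e_n'(T)-\min e'(T)-(e_n'-e')(y)|\le\|e_n'-e'\|\diam(T),
\]
with the Euclidean diameter, and similarly on $S$. Subtracting the identities for $L_n$ and $L$ and dividing by $\|L_n-L\|$, we get $|\dot L|\lesssim\diam(S)+\diam(T)$ on $S\times T$. Letting the diameters tend to zero, we find for each $x\in X_\ppp$ a point $y$ with
\[
 (x,y)\in\Gamma\quad\text{and}\quad L(x,y)=\dot L(x,y)=0.
\]
If $\dot e'=0$, then the non-zero affine function $\dot e+\dot\beta$ vanishes on $X_\ppp$, which is impossible. So $\dot e'\ne0$, and it is orthogonal to $e'$ because $\|e_n'\|=1$. The two equations thus determine $y$ as an affine function of $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We may assume that $1<s\le2$, since otherwise no $X^v$ is admissible. Let $v$ satisfy Lemmas \ref{lem:L2} and \ref{lem:clean}, and restrict the given map to a cylinder $U$. Take the limits from Lemma \ref{lem:sequence} and pass to a subsequence along which $(L_n-L)/\|L_n-L\|$ converges. In Proposition \ref{prop:ends}, one word $\jjj$ of length $m$ serves infinitely many $n$. So Lemma \ref{lem:diff} applies with $S=X_\iii$ and $T=Y_\jjj$. We obtain an affine map $G$ with $(x,Gx)\in\Gamma$ for all $x\in X_\ppp$. In particular, $G(X_\ppp)\subset Y$.

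We have $e'\circ G=e+\beta$. If $G$ were not invertible, it would factor through $e$. As $e(X_\ppp)$ contains an interval, $Y$ would then contain a line segment. So $G$ is invertible. It remains to show that $G(X_\ppp)$ contains a cylinder of $Y$, since its preimage is then open in $X$.

Let $\bbb',\ccc'$ be the words of Lemma \ref{lem:solid} for $Y$. Call $y\in Y$ \emph{recurrent} if its coding contains $\bbb'\ccc'$ infinitely often. Let $F_n$ be charts converging to $(\Gamma,L)$.

We first show that if $(x,y),(x,\tilde y)\in\Gamma$ and $y$ is recurrent, then $y=\tilde y$. Take $x_n,\tilde x_n\to x$ with $F_nx_n\to y$ and $F_n\tilde x_n\to\tilde y$. Let $\kkk$ be a long word with $y\in Y_{\kkk\bbb'\ccc'}$, and put $\delta=\omega(h'(\kkk\bbb'))$. By (B) and \eqref{eq:C1}, for large $n$ the set $F_n^{-1}(Y_{\kkk\bbb'})$ contains a $\delta$-chain through $x_n$ which horizontally crosses a fixed neighbourhood of $e(x)$. Since $h(x_n,\tilde x_n)\to0$, some point $\hat x_n$ of this chain has $\roo(\hat x_n,\tilde x_n)\le\delta$. Hence $h'(F_n\hat x_n,F_n\tilde x_n)\le\omega(\delta)$, and so $h'(y,\tilde y)\le\max\{h'(\kkk\bbb'),\omega(\delta)\}$. Letting $|\kkk|\to\infty$ gives $y=\tilde y$.

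The non-recurrent points form a set of dimension less than $s'$, while $\dimh G(X_\ppp)=s\ge s'$ by Lemma \ref{lem:balanced}. So $Gx_0$ is recurrent for some $x_0\in X_\ppp$. Choose $\kkk$ with $Gx_0\in Y_{\kkk\bbb'\ccc'}$, so long that $h'(\kkk\bbb')\le r_0$ and $\omega(h'(\kkk\bbb'))\le h(\ppp)$. Since $(x_0,Gx_0)\in\Gamma$, the set $F_n(X_\ppp)$ meets $Y_{\kkk\bbb'\ccc'}$ for large $n$. By (B) and \eqref{eq:ultra}, it then contains this cylinder. Thus every $y\in Y_{\kkk\bbb'\ccc'}$ satisfies $(x,y)\in\Gamma$ for some $x\in X_\ppp$, and $y=Gx$ if $y$ is recurrent. Recurrent points are dense, so $Y_{\kkk\bbb'\ccc'}\subset G(X_\ppp)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:A}]
Admissibility follows from $P(1)>P(3)>0$ and Lemma \ref{lem:interior}. Let $Y$ be admissible and quasisymmetrically equivalent to $X^v$. By Theorem \ref{thm:A}, a cylinder of $Y$, and hence $Y$ itself, is an affine image of a compact open subset of $X^v$. After conjugation, the maps $\psi_i$ are affine bijections between compact open subsets of $X^v$. There are only countably many such maps, by Lemma \ref{lem:finite}.

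An affine conjugacy between two systems with the same tuple $\A$ has a linear part commuting with all the $A_i$. By domination and irreducibility, it is scalar. So each conjugacy class meets $\R^{2N}$ in a subset of a three-dimensional subspace. As $2N>3$, the last claim follows from Fubini's theorem.
\end{proof}

\section{The quasisymmetry group}\label{sec:group}

Let $X$ be as in Theorem \ref{thm:B}, and let $\GG$ be the group generated by the maps $\fii_i$. The results of Sections \ref{sec:typical}--\ref{sec:affine} are used here only through Proposition \ref{prop:teeth} and Lemma \ref{lem:diff}.

\begin{lemma}\label{lem:free}
The matrices $A_i$ are free generators of a free group. No non-trivial element of this group has $1$ or $-1$ as an eigenvalue, and the trace of an element determines its cyclically reduced length. The stabilizer of any line is cyclic, possibly trivial.
\end{lemma}

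\begin{proof}
By algebraic independence, a rational identity with rational coefficients which holds for our matrices holds for all matrices. Specialize to $A_i=R_i\diag(T,T^{-1})R_i^{-1}$, with $2N$ distinct eigenlines. The trace of a cyclically reduced word of length $n\ge1$ is then a Laurent polynomial in $T$ of degree exactly $n$. Indeed, the coefficient of $T^n$ is the trace of a product of rank one projections in which, cyclically, no image equals the adjacent kernel. Since the determinants are $1$, this proves all but the last claim. A stabilizer is solvable, and solvable subgroups of free groups are cyclic.
\end{proof}

Let $f\colon U\to U'$ be a quasisymmetric homeomorphism between compact open subsets of $X$. For a long word $\iii$, let $\jjj(\iii)$ be the longest word with $f(X_\iii)\subset X_{\jjj(\iii)}$, and put $f_\iii=\fii_{\jjj(\iii)}^{-1}\circ f\circ\fii_\iii$. We use the same notation for any open embedding $F\colon X\to X$. Note that $(f_\iii)_\kkk=f_{\iii\kkk}$. Two such embeddings are \emph{$m$-close} if they map each cylinder of level at most $m$ onto the same set.

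\begin{lemma}\label{lem:tame}
There is $C$ such that, for all long $\iii$ and all $\kkk$, the set $f_\iii(X_\kkk)$ lies in a cylinder of level at least $|\kkk|/C-C$ and is a union of cylinders of level at most $C(|\kkk|+1)$.
\end{lemma}

\begin{proof}
By the covering condition, the interiors of the intervals $e(X_i)$ cover the interior of $e(X)$. By compactness of $E$, there is $c>0$ such that, for each word $\uuu$, the graph which joins $i$ and $j$ when $|t(X_{\uuu i})\cap t(X_{\uuu j})|\ge c\ell(\uuu)$ is connected. If $i\ne j$ are joined, then there are extensions of $\uuu i$ and $\uuu j$, as deep as Proposition \ref{prop:teeth} requires, whose projections overlap in length $\gtrsim\ell(\uuu)$. For long $\uuu$, the proposition gives $x\in X_{\uuu i}$ and $\tilde x\in X_{\uuu j}$ with $\tau(fx\wedge f\tilde x)\gtrsim\tau(\uuu)$.

Fix a long $\iii$. There is $T\approx\tau(\iii)$ such that $\tau(fx\wedge f\tilde x)\ge T$ for all these pairs and all extensions $\uuu$ of $\iii$. Say that two points are equivalent if they have a common prefix of eccentricity at least $T$. This is an equivalence relation with open classes. By continuity, $f(X_\uuu)$ lies in one class for all sufficiently long extensions $\uuu$ of $\iii$. If this holds for $\uuu1,\ldots,\uuu N$, then it holds for $\uuu$, by connectedness of the graph. So it holds for $\iii$, which gives $\tau(\jjj(\iii))\gtrsim\tau(\iii)$. The same estimate for $f^{-1}$ and $\jjj(\iii)$ gives the reverse inequality.

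Thus $\jjj(\iii\kkk)=\jjj(\iii)\uuu$ with $\tau(\uuu)\approx\tau(\kkk)$, which yields the first claim. Now consider a cylinder which meets $f(X_{\iii\kkk})$ and has eccentricity at least a large multiple of $\tau(\iii\kkk)$. Its preimage lies in a cylinder which meets $X_{\iii\kkk}$ and is too eccentric to contain it, and which is therefore contained in it. This yields the second claim.
\end{proof}

Consequently, every sequence of maps $f_\iii$ has a subsequence converging uniformly to an open embedding $F$, whose terms are eventually $m$-close to $F$ for each $m$.

\begin{lemma}\label{lem:symm}
If an affine map $G$ takes a compact open set $U\subset X$ onto an open subset of $X$, then $G\in\GG$, and near each point of $U$ it is of the form $\fii_\jjj\circ\fii_\iii^{-1}\colon X_\iii\to X_\jjj$.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:tame} and \ref{lem:finite}, there are only finitely many maps $G_\iii$. Let $X_\uuu\subset U$. Then $H:=G_{\uuu1^n}=G_{\uuu1^{n+k}}$ for some $n,k\ge1$. This means that $H\fii_1^k=\fii_\jjj H$ for some word $\jjj$. The determinants of the $A_i$ are algebraically independent, so $\jjj=1^k$, and $H$ commutes with $\fii_1^k$. The same argument for $H$ and the letter $2$ gives $l\ge1$ and a word $\ppp$ with $H\fii_2^lH^{-1}=\fii_\ppp\fii_2^l\fii_\ppp^{-1}$. Hence
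\[
 \tr(A_1^kA_\ppp A_2^lA_\ppp^{-1})=\tr(A_1^kA_2^l).
\]
Write $\ppp=1^a\kkk2^b$, where $\kkk$ neither begins with $1$ nor ends with $2$. The cyclically reduced lengths of the two sides are $k+l+2|\kkk|$ and $k+l$. So $\kkk$ is empty, by Lemma \ref{lem:free}.

Therefore $\fii_1^{-a}H$ commutes with both $\fii_1^k$ and $\fii_2^l$, and fixes their two distinct fixed points. The eigenspace of its linear part for the eigenvalue $1$ is non-trivial and invariant under $A_1^k$ and $A_2^l$. By Lemma \ref{lem:free}, it is $\R^2$. So $H=\fii_1^a$, and $G$ replaces the prefix $\uuu1^n$ by some word.

Let $\fii_\jjj\fii_\iii^{-1}$ be the reduced form of $G$ in the free group $\GG$. By its uniqueness, $\iii$ is a prefix of $\uuu111\cdots$. As $\uuu$ was arbitrary, $X_\iii$ contains a dense subset of $U$, and hence $U\subset X_\iii$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We may assume that $f\colon U\to U'$ is as above. By Lemma \ref{lem:symm}, it suffices to show that $f_\iii$ is affine for all long $\iii$.

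Let $\mathcal C$ be the compact set of all triples $(F,e,e')$ which are limits of $(f_\iii,t_\iii,t_{\jjj(\iii)})$ as $|\iii|\to\infty$. If $(F,e,e')\in\mathcal C$, then $F_\kkk$ appears in $\mathcal C$ together with $e_\kkk$, for every word $\kkk$. By Lemma \ref{lem:tame}, $\diam f(X_\iii)\approx\ell(\jjj(\iii))$. So \eqref{eq:qs} with $r=\ell(\iii)$ shows that $e(x)=e(y)$ if and only if $e'(Fx)=e'(Fy)$. Hence
\[
 e'\circ F=g\circ e
\]
for a continuous injective function $g$ on the interval $e(X)$.

Let $\mathcal A$ be the set of affine maps $F$ which occur in $\mathcal C$. It is finite by Lemmas \ref{lem:tame} and \ref{lem:finite}, it is contained in $\GG$, and it is closed under $F\mapsto F_\kkk$. Choose $m$ such that no two distinct elements of $\mathcal A$ are $(m-1)$-close. If $F$ is $m$-close to $G\in\mathcal A$, then $F_i$ is $(m-1)$-close to $G_i$, and the two maps have the same word $\jjj(i)$. By induction we obtain the following shadowing property:
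\begin{itemize}
\item[(S)] If $F_{x|_n}$ is $m$-close to an element of $\mathcal A$ for every $n\ge n_0$, then $Fx=Gx$ for a map $G\in\GG$ which depends only on $F$ and $x|_{n_0}$.
\end{itemize}
In particular, it is enough to show that every $F$ in $\mathcal C$ belongs to $\mathcal A$. Indeed, $f_\iii$ is then $m$-close to $\mathcal A$ for all long $\iii$, and (S) shows that it is affine.

\emph{Step 1: if $g$ is affine, then $F$ is affine.} Consider a convergent sequence of triples with affine $g$ and pairwise distinct directions $\Ker(e)$. Since $F_n(X_\kkk)=F(X_\kkk)$ for large $n$, Lemma \ref{lem:diff} applies along a subsequence, with $S=X_\kkk$ and $T=F(X_\kkk)$. So the limit map is affine. By compactness, there is a finite set $\mathcal B\subset X_F$ such that $F$ is $m$-close to $\mathcal A$ whenever $g$ is affine and $\Ker(e)\notin\mathcal B$.

Fix a triple with affine $g$. The words $\kkk$ with $A_\kkk^{-1}\Ker(e)\in\mathcal B$ lie in finitely many cosets $\langle\gamma\rangle\kkk_0$ of the stabilizer of $\Ker(e)$. The reduced forms of $\gamma^n\kkk_0$ accumulate on at most two infinite words. So every word has an extension $\uuu$ such that none of the extensions of $\uuu$ lies in these cosets. By (S), $F$ agrees on $X_\uuu$ with some $G\in\GG$, and $e'\circ G=g\circ e$. Only one element of $\GG$ can satisfy this equation, since otherwise a non-trivial element would have the eigenvalue $1$. So $F=G$ on a dense set, and hence everywhere.

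\emph{Step 2: $g$ is always affine.} By the covering condition, every subinterval of $e(X)$ contains an interval lying in the interior of the projections of two cylinders which are as deep below their common prefix as Proposition \ref{prop:teeth} requires. Apply \eqref{eq:coarse} to the approximating maps. The normalized factors $D$ stay away from $0$ and $\infty$ because $g$ is continuous and injective. So $g$ is bi-Lipschitz on the middle third of this interval. Hence $g$ has a non-zero derivative at a dense set of interior points $\xi$.

Fix such a $\xi$, and let $e(x)=\xi$. The function attached to $F_{x|_n}$ is an affine rescaling of the restriction of $g$ to $e(X_{x|_n})$. So all limit points of these triples have affine $g$, and their maps lie in $\mathcal A$ by Step 1. By (S), $Fx=Gx$ for some $G\in\GG$.

Repeated use of the covering condition shows that over each interior point of $e(X)$ there are uncountably many $x$ for which this point is interior to every $e(X_{x|_n})$. Since $\GG$ is countable, one $G\in\GG$ agrees with $F$ at two points over $\xi$. Its linear part then maps $\Ker(e)$ to $\Ker(e')$. So $e'\circ G=\bar G\circ e$ for an affine function $\bar G$, and $g(\xi)=\bar G(\xi)$.

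The elements of $\GG$ whose linear part maps $\Ker(e)$ to $\Ker(e')$ form a coset $G_0\langle\gamma\rangle$. If $\gamma$ is trivial, then $g=\bar G_0$ and we are done. Otherwise, $\gamma$ induces on $\R$ an affine map with slope $\kappa\ne\pm1$ and a fixed point $\xi_0$. The function
\[
 \xi\mapsto\frac{\bar G_0^{-1}(g(\xi))-\xi_0}{\xi-\xi_0}
\]
is continuous on $e(X)\setminus\{\xi_0\}$. On a dense set, and hence everywhere, it takes values in the countable closed set $\{\kappa^n:n\in\mathbb Z\}\cup\{0\}$. So it is constant on each side of $\xi_0$, and $g$ is affine on each side.

It remains to consider the case where $\xi_0$ is an interior point of $e(X)$. By Step 1, applied to the cylinders lying on one side, $F$ agrees with a single $G_-\in\GG$ on $\{e<\xi_0\}$ and with a single $G_+\in\GG$ on $\{e>\xi_0\}$. There are two points of $X$ over $\xi_0$ which are limits of points from both sides. So $G_+^{-1}G_-$ has two fixed points and is the identity by Lemma \ref{lem:free}. Hence $g$ is affine.

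Steps 1 and 2 prove the first claim of the theorem. Conversely, every element of $V_N$ is affine on each set of a finite partition of $X$ into cylinders, and is therefore bi-Lipschitz.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR} R.~Anttila and A.~Rutar. Fibre stability for dominated self-affine sets. arXiv:2412.06579.

\bibitem{BK} A.~Banaji and I.~Kolossv\'ary. Intermediate dimensions of Bedford--McMullen carpets with applications to Lipschitz equivalence. \emph{Adv. Math.} 449, 2024.

\bibitem{BHR} B.~B\'ar\'any, M.~Hochman, and A.~Rapaport. Hausdorff dimension of planar self-affine sets and measures. \emph{Invent. Math.} 216, 2019.

\bibitem{BKM} B.~B\'ar\'any, A.~K\"aenm\"aki, and I.~D.~Morris. Domination, almost additivity, and thermodynamic formalism for planar matrix cocycles. \emph{Israel J. Math.} 239, 2020.

\bibitem{BKR} B.~B\'ar\'any, A.~K\"aenm\"aki, and E.~Rossi. Assouad dimension of planar self-affine sets. \emph{Trans. Amer. Math. Soc.} 374, 2021. arXiv:1906.11007.

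\bibitem{BKY} B.~B\'ar\'any, A.~K\"aenm\"aki, and H.~Yu. Finer geometry of planar self-affine sets. arXiv:2107.00983.

\bibitem{BM} M.~Bonk and S.~Merenkov. Quasisymmetric rigidity of square Sierpi\'nski carpets. \emph{Ann. of Math.} 177, 2013.

\bibitem{CP} D.~Cooper and T.~Pignataro. On the shape of Cantor sets. \emph{J. Differential Geom.} 28, 1988.

\bibitem{DS} G.~David and S.~Semmes. \emph{Fractured fractals and broken dreams}. Oxford University Press, 1997.

\bibitem{Dorronsoro} J.~R.~Dorronsoro. A characterization of potential spaces. \emph{Proc. Amer. Math. Soc.} 95, 1985.

\bibitem{Falconer} K.~J.~Falconer. The Hausdorff dimension of self-affine fractals. \emph{Math. Proc. Cambridge Philos. Soc.} 103, 1988.

\bibitem{FM} K.~J.~Falconer and D.~T.~Marsh. On the Lipschitz equivalence of Cantor sets. \emph{Mathematika} 39, 1992.

\bibitem{FN} L.~Funar and Y.~Neretin. Diffeomorphism groups of tame Cantor sets and Thompson-like groups. \emph{Compos. Math.} 154, 2018.

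\bibitem{Heinonen} J.~Heinonen. \emph{Lectures on analysis on metric spaces}. Springer, 2001.

\bibitem{KOR} A.~K\"aenm\"aki, T.~Ojala, and E.~Rossi. Rigidity of quasisymmetric mappings on self-affine carpets. \emph{Int. Math. Res. Not.}, 2018. arXiv:1607.02244.

\bibitem{LX} E.~Le Donne and X.~Xie. Rigidity of fiber-preserving quasisymmetric maps. \emph{Rev. Mat. Iberoam.} 32, 2016.

\bibitem{Mackay} J.~M.~Mackay. Assouad dimension of self-affine carpets. \emph{Conform. Geom. Dyn.} 15, 2011.

\bibitem{PS} Y.~Peres and W.~Schlag. Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions. \emph{Duke Math. J.} 102, 2000.

\bibitem{PSS} Y.~Peres, K.~Simon, and B.~Solomyak. Self-similar sets of zero Hausdorff measure and positive packing measure. \emph{Israel J. Math.} 117, 2000.

\bibitem{RYZ} H.~Rao, Y.-M.~Yang, and Y.~Zhang. Invariance of multifractal spectrum of uniform self-affine measures and its applications. arXiv:2005.07451.

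\bibitem{Solomyak} B.~Solomyak. Measure and dimension for some fractal families. \emph{Math. Proc. Cambridge Philos. Soc.} 124, 1998.

\end{thebibliography}

\end{document}
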